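\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\br}{{\mathbf r}}

\title[Limit periodicity on complex Julia sets]{Noncommutative Perron--Frobenius--Ruelle theorem and limit periodicity on complex Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the orthogonal polynomials of a Gibbs measure with an arbitrary H\"older potential on the disconnected Julia set of a hyperbolic polynomial of degree $d$. The Julia set need not be real. We prove Szeg\H o--Widom asymptotics parametrized by the $d$-adic integers, and we show that the matrix of multiplication by $z$ is asymptotically limit periodic. A sum of two pressures decides whether the limit matrix splits. Bellissard's conjecture is a special case. For the balanced measure the asymptotics hold for every hyperbolic polynomial.
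\end{abstract}

\maketitle

\section{Introduction and Main results}

Let $f$ be a complex polynomial of degree $d\ge2$, with filled Julia set $K$ and Julia set $J=\partial K$. We always assume that $f$ is hyperbolic: its iterates satisfy $|(f^j)'|\ge cQ^j$ on $J$, with $Q>1$. After an affine change of variable $f$ is monic. Let $\Omega$ be the basin of infinity and $g$ its Green function, extended by zero to $K$. Let $\Phi(z)=z+O(1)$ be the B\"ottcher function, so that $\Phi\circ f=\Phi^d$ and $|\Phi|=e^g$.

A real H\"older function $\phi$ on $J$ defines the operator
$$
\cL_\phi\psi(w)=\sum_{f(z)=w}e^{\phi(z)}\psi(z).
$$
The Perron--Frobenius--Ruelle (PFR) theorem \cite{PU} provides a number $\cP(\phi)$ (the pressure), a continuous function $h_\phi>0$, and a probability measure $\mu_\phi$ with support $J$ such that $\cL_\phi^*\mu_\phi=e^{\cP(\phi)}\mu_\phi$ and, uniformly on $J$,
\begin{equation}\label{PFR}
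e^{-j\cP(\phi)}\cL_\phi^j\psi\to h_\phi\int\psi\,d\mu_\phi,\qquad\psi\in C(J).
\end{equation}
We call $\mu_\phi$ a Gibbs measure. The invariant Gibbs measures are among these. A constant $\phi$ gives the balanced measure $\omega$, which is the harmonic measure of $\Omega$.

Let $p_n=\gamma_nP_n$, with $P_n$ monic and $\gamma_n>0$, be the orthonormal polynomials of $\mu=\mu_\phi$. Put
$$
M_{ab}=\langle zp_b,p_a\rangle,\qquad a_n=M_{n,n-1}=\gamma_{n-1}/\gamma_n .
$$
Then $M=M(\mu)$ is a Hessenberg matrix: $M_{ab}=0$ for $a>b+1$. For real $J$ it is the Jacobi matrix of $\mu$.

Bellissard conjectured that for real $J$ the matrix $M(\omega)$ is limit periodic, that is, its diagonals are uniform limits of periodic sequences. This was proved for special families in \cite{BBM,BGH2} and for sufficiently hyperbolic polynomials in \cite{PVY}; see also \cite{BGVY}. Volberg and Yuditskii \cite{VY} proposed to derive it from a noncommutative PFR theorem, and obtained a Lipschitz estimate by means of a two weight Hilbert transform. The conjecture is listed as open in \cite{EKLY}. These works use the three term recurrence, which disappears off the line. In the plane the identity $P_{dn}=P_n\circ f$ for $\omega$ survives \cite{BGH1}, but it concerns only degrees divisible by $d$.

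We treat the complex case and all H\"older potentials. Let $\ZZ_d=\varprojlim\ZZ/d^j\ZZ$. We write $n\rightsquigarrow\kappa$ if $n\to+\infty$ and, at the same time, $n\to\kappa$ in $\ZZ_d$.

\begin{theorem}\label{main}
Let $J$ be disconnected and let $\mu$ be a Gibbs measure. For every $\kappa\in\ZZ_d$ there are a normal operator $N_\kappa$ on $\ell^2(\ZZ)$ and a holomorphic function $F_\kappa$ on the universal cover of $\Omega$ such that, as $n\rightsquigarrow\kappa$,
\begin{equation}\label{limits}
M_{n+a,n+b}\to(N_\kappa)_{ab}\quad(a,b\in\ZZ),\qquad P_n\Phi^{-n}\to F_\kappa\quad\text{locally uniformly}.
\end{equation}
The limits are continuous in $\kappa$. In particular, every diagonal of $M$ is the sum of a limit periodic sequence and a sequence tending to zero.
\end{theorem}

Asymptotics of this kind are known for finite systems of smooth curves \cite{W} and for homogeneous subsets of the line \cite{PY}. Our domains lie outside that theory, since the sum of $g$ over its critical points diverges.

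The behavior at $\kappa=0$ is governed by
$$
\hat\phi=-\phi-2\log|f'|,\qquad\hat\mu=\mu_{\hat\phi},\qquad\Delta=\cP(\phi)+\cP(\hat\phi).
$$

\begin{theorem}\label{phase}
Let $J$ be disconnected. If $\Delta>0$, then $\inf a_n>0$. If $\Delta\le0$, then $a_n\to0$ as $n\rightsquigarrow0$, and $N_0$ is the orthogonal sum of two one-sided matrices:
\begin{equation}\label{split}
(N_0)_{st}=M(\mu)_{st},\qquad(N_0)_{-1-s,-1-t}=M(\hat\mu)_{ts},\qquad s,t\ge0.
\end{equation}
In this case every diagonal of $M$ is itself limit periodic.
\end{theorem}

Convexity of the pressure and Bowen's formula give
\begin{equation}\label{dim}
\Delta\ge2\cP(-\log|f'|)>0\qquad\text{if }\dim J>1.
\end{equation}
On the other hand, a real hyperbolic Julia set is disconnected, and on it $\Delta<0$ for $\phi=-t\log|f'|$, $0\le t\le2$, by \cite[Section 5]{VY}. So we get the following.

\begin{corollary}
If $J$ is real, the Jacobi matrix of every Gibbs measure is a compact perturbation of a limit periodic one. For $\phi=-t\log|f'|$, $0\le t\le2$, it is limit periodic. The case $t=0$ is Bellissard's conjecture.
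\end{corollary}

The last result completes the picture for the balanced measure.

\begin{theorem}\label{conn}
Let $J$ be connected and $\mu=\omega$. Then $P_n\Phi^{-n}\to1$ locally uniformly in $\Omega$, and $M_{n+a,n+b}$ tends to the coefficient of $\zeta^{a-b}$ in the map $\Psi(\zeta)$ inverse to $\Phi$.
\end{theorem}

Our noncommutative PFR theorem (Theorem \ref{NC}) differs from the exponential estimate asked for in \cite{VY}, and we obtain no rate of convergence. It says that limits of shifts of $M$ generate irreducible representations of a $C^*$-algebra built from $f$. Two limits with the same $\kappa$ are intertwined by a power of $\Phi$, and Schur's lemma makes them equal. The two weights used below, and the sum of pressures $\Delta$, come from \cite{VY}. For $\mu=\omega$ the measure $\hat\mu$ in \eqref{split} was found, in the real cases treated there, in \cite{SY,PVY}.

\section{Limit periodicity from noncommutative PFR theorem}\label{reduction}

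We normalize $\cP(\phi)=0$, extend $\phi$ to a H\"older function on $\CC$, and write $\cL=\cL_\phi$, $\hL=\cL_{\hat\phi}$. When $j$ is fixed we put
$$
T=f^j,\qquad D=d^j,\qquad W=\exp\sum_{s<j}\phi\circ f^s .
$$
Thus $\cL^j$ and $\hL^j$ are sums over the fibers of $T$ with the weights $W$ and $W^{-1}|T'|^{-2}$. Norms of functions are taken in $L^2(\mu)$, and $\Pi_n$ is the orthogonal projection onto the polynomials of degree $<n$. The sign $\oint$ includes the factor $1/2\pi i$, and the default contour is a large circle. Put
$$
\cC u(z)=\int\frac{u(x)\,d\mu(x)}{z-x},\qquad r_n=\cC\bar p_n,\qquad
G_n(z,\zeta)=\frac1{\zeta-z}-\sum_{k<n}p_k(z)r_k(\zeta).
$$
Then $r_n=\gamma_n^{-1}z^{-n-1}+\dots$ at infinity, $\oint p_br_a\,dz=\delta_{ab}$, and $G_n(\cdot,\zeta)=(1-\Pi_n)(\zeta-\cdot)^{-1}$.

\begin{lemma}\label{gamma}
We have $\gamma_n\asymp\gamma_{\lfloor n/d\rfloor}$. Hence $a_n\asymp1$ if $d\nmid n$, and $a_{dn}\asymp a_n$. Also $a_n\le\max_J|z|$.
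\end{lemma}

\begin{proof}
Every polynomial has a unique expansion
\begin{equation}\label{digits}
h=\sum_{k<d}z^k\,h_k\circ f,\qquad \deg h=\max_k(k+d\deg h_k),\qquad\|h\|^2\asymp\sum_k\|h_k\|^2 .
\end{equation}
The last relation holds because $\|h\|^2=\int\cL|h|^2d\mu$ and the Vandermonde matrices of the fibers over $J$ are uniformly invertible. Now use that $\gamma_n^{-1}$ is the least norm of a monic polynomial of degree $n$. The bound on $a_n=\langle zp_{n-1},p_n\rangle$ is clear.
\end{proof}

We now state three theorems, whose proofs are postponed to Sections \ref{sgrowth}--\ref{sNC}.

\begin{theorem}\label{growth}
For $t>0$ there is $C=C(t)$ such that, for all $n$ and $g(z),g(\zeta)\ge t$,
\begin{gather}
|h(z)|\le C\gamma_ne^{ng(z)}\|h\|\quad\text{if }\deg h\le n,\label{g1}\\
|r_n(\zeta)|\le\|G_n(\cdot,\zeta)\|\le C\gamma_n^{-1}e^{-ng(\zeta)},\label{g2}\\
|(\zeta-z)G_n(z,\zeta)|\le Ce^{n(g(z)-g(\zeta))}.\label{g3}
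\end{gather}
\end{theorem}

Fix a small $\tau>0$ and put
$$
U=\{g<2d\tau\},\qquad U_j=f^{-j}(U),\qquad\Gamma_j=\{g=\tau d^{-j}\}\quad(j\ge-1).
$$
We choose $\tau$ so that all $\Gamma_j$ and $\partial U_j$ are smooth, $\overline U\setminus K$ contains no critical point of $f$, and $U$ is disconnected if $J$ is. The components of $U_j$ are Jordan domains.

A {\it pair on $U_i$} is $\xi=(p,r)$, where $p$ is bounded and holomorphic in $U_i$, $r$ is holomorphic in $U_i\setminus J$, and $r-\cC\bar p$ extends holomorphically to $U_i$. Given $n$ and $j\ge i$, put $m_j=\lfloor n/d^j\rfloor$, $\lambda_j=\gamma_{m_j}e^{m_j\tau}$, and
$$
X_j(\xi)=\max_{\Gamma_0}\Bigl(\lambda_j^{-1}(\cL^j|p|^2)^{1/2}+\lambda_j(\hL^j|r|^2)^{1/2}\Bigr).
$$
For $m\ge L\ge1$ let $\Lambda(m)=\max_{|s|,|s'|\le L}\gamma_{m+s}/\gamma_{m+s'}$. Lemma \ref{gamma} gives
\begin{equation}\label{Lam}
\Lambda(m_{j-1})\le C_0\Lambda(m_j),
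\end{equation}
where $C_0\ge1$ does not depend on $L$.

\begin{theorem}[two weight estimate]\label{TW}
There are $L$ and $C$ such that for every pair $\xi=(p,r)$ on $U_i$, all $j\ge i$, and all $n$ with $m_j\ge L$,
$$
X_j(\xi)\le C\Lambda(m_j)\|p\|+(2C_0)^{i-j}X_i(\xi).
$$
\end{theorem}

Fix this $L$. Call a sequence $n\rightsquigarrow\kappa$ {\it regular} if $\limsup_n\Lambda(m_j)$ is bounded on an infinite set of $j$. The elements of this set are the {\it good} levels. If $\inf a_n>0$, all levels are good.

\begin{lemma}\label{reg}
If $\kappa\notin\ZZ$, all sequences $n\rightsquigarrow\kappa$ are regular, with the same good levels.
\end{lemma}

\begin{proof}
Write $\kappa_0=\kappa$ and $\kappa_j=\epsilon_j+d\kappa_{j+1}$ with $0\le\epsilon_j<d$. Take $s$ with $d^s>L+d+dL$. By Lemma \ref{gamma}, we may declare $j$ good if $\kappa_j$ is not congruent modulo $d^s$ to an integer $i_j\in[-L,L]$. Suppose that $i_j$ exists for all large $j$. Then $i_j\equiv\epsilon_j+di_{j+1}$, and by the choice of $s$ this is an equality. Hence $\kappa_j-i_j=d(\kappa_{j+1}-i_{j+1})$ is divisible by every power of $d$, and $\kappa\in\ZZ$.
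\end{proof}

For finitely supported $x\in\ell^2(\ZZ)$ put $p_x=\sum x_ap_{n+a}$, $r_x=\cC\bar p_x$, and $\xi_x=(p_x,r_x)$. Along a regular sequence $\gamma_{n+a}\asymp\gamma_n$ for each $a$: apply Lemma \ref{gamma} $j$ times, with $j$ good and $d^j>|a|$. So $X_0(\xi_x)$ is bounded, by \eqref{g1} and \eqref{g2}. Theorem \ref{TW} now gives, with $C$ independent of $x$,
\begin{equation}\label{good}
\limsup_nX_j(\xi_x)\le C\|x\|\qquad\text{for all good }j\ge j(x).
\end{equation}

Consider the averaging operators
$$
E_j\psi(z)=\frac1D\sum_{T(z')=T(z)}\psi(z').
$$
They are bounded on $L^2(\mu)$, and $E_j^*=W^{-1}E_jW$. They map polynomials to polynomials and do not raise the degree. Let $\fA$ be the norm closed algebra generated by all $E_j$ and by the multiplications by $z$ and $\bar z$. It contains $C(J)$, so it is a separable $C^*$-algebra (compare \cite{KW}). After passing to a subsequence, the limits
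$$
\pi(A)_{ab}=\lim_n\langle Ap_{n+b},p_{n+a}\rangle,\qquad A\in\fA,
$$
exist. They define operators on $\ell^2(\ZZ)$ with $\|\pi(A)\|\le\|A\|$ and $\pi(A^*)=\pi(A)^*$.

\begin{theorem}[noncommutative PFR theorem]\label{NC}
Let $J$ be disconnected and let the sequence be regular. Then $\pi$ is an irreducible $*$-representation of $\fA$. Every closed invariant subspace of $\pi(z)$ is also invariant under $\pi(\bar z)$.
\end{theorem}

Let us derive the uniqueness of limits. Since $\Phi^{d^l}=\Phi\circ f^l$, we can fix a power $q>2L$ of $d$ for which $\Phi^q$ is single valued on $\{g\ge\tau\}$. Suppose that $qd^j$ divides $n'-n$, and mark by primes the objects built from $n'$. Move the contour to $\Gamma_j$, substitute $w=T(z)$, and apply the Cauchy inequality in each fiber. This gives
\begin{equation}\label{pairing}
\Bigl|\oint p_x\,r'_y\,\Phi^{n'-n}dz\Bigr|\le C\,\frac{\gamma_{m_j}}{\gamma_{m'_j}}\,X_j(\xi_x)X'_j(\xi'_y).
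\end{equation}

\begin{theorem}\label{unique}
Let $J$ be disconnected. If $\kappa\notin\ZZ$ or $\inf a_n>0$, then the limits \eqref{limits} exist and $N_\kappa$ is normal.
\end{theorem}

\begin{proof}
The entries of $M$ are bounded, and the functions $P_n\Phi^{-n}$ form a normal family by \eqref{g1}. So it is enough to compare two sequences $n,n'\rightsquigarrow\kappa$ along which they converge, and we may pass to subsequences freely. Both sequences are regular, with the same good levels. They give representations $\pi,\pi'$. Put
$$
Y_{ab}=\lim\frac{\gamma_{n'}}{\gamma_n}\oint p_{n+b}\,r_{n'+a}\,\Phi^{n'-n}dz,\qquad
\rho_j=\lim\frac{\gamma_{n'}\gamma_{m_j}}{\gamma_n\gamma_{m'_j}}\in(0,\infty),
$$
and define $Y'$ by exchanging $n$ and $n'$. Before the limit, $Y$ is the matrix of the map sending $h$ to the polynomial part of $(\gamma_{n'}/\gamma_n)h\Phi^{n'-n}$. Hence $Y_{ab}=0$ for $a>b$, $Y_{aa}>0$, and $Y_{00}=1$. Near infinity, multiplication by $\Phi^{n'-n}$ commutes with $z$, and with $E_j$ once $D$ divides $n'-n$. Therefore
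\begin{equation}\label{inter}
Y'Y=YY'=I,\qquad Y\pi(z)=\pi'(z)Y,\qquad Y\pi(E_j)=\pi'(E_j)Y.
\end{equation}
Indeed, each entry of these products is a sum of a fixed finite number of terms, and the discarded terms $O(1/z)$ do not affect a given entry when $n,n'$ are large.

By \eqref{good} and \eqref{pairing}, $|\langle Yx,y\rangle|\le C\rho_j\|x\|\|y\|$ for finitely supported $x,y$ and large good $j$. The same holds for $Y'$ with $\rho_j^{-1}$. Since $Y_{00}=Y'_{00}=1$, we get $\rho_j\asymp1$ on the good levels. So $Y$ and $Y'$ are bounded.

The operators $\pi(z),\pi'(z)$ are normal. By the Fuglede--Putnam theorem and \eqref{inter}, $Y\pi(A)=\pi'(A)Y$ for all $A\in\fA$. Thus $Y^*Y$ commutes with $\pi(\fA)$ and is a scalar. Then $Y^*$ is a multiple of the upper triangular matrix $Y'$, so $Y$ is diagonal. Its diagonal entries are positive and have the same modulus. Hence $Y=I$ and $\pi(z)=\pi'(z)$.

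Finally, before the limit,
$$
P_n\Phi^{-n}=\sum_{-n'\le a\le0}Y_{a0}\,\frac{\gamma_{n'+a}}{\gamma_{n'}}\,\Phi^a\cdot P_{n'+a}\Phi^{-n'-a}+O(z^{-n'-1}).
$$
A given Taylor coefficient at infinity involves only a fixed number of terms. So $P_n\Phi^{-n}$ and $P_{n'}\Phi^{-n'}$ have the same limit.
\end{proof}

\section{Uniform bounds outside the Julia set}\label{sgrowth}

Here we prove Theorem \ref{growth}. The operator $(1-\Pi_n)z\Pi_n$ has rank one and norm $a_n$. As $z$ is normal, $(1-\Pi_n)\bar z\Pi_n$ has the same Hilbert--Schmidt norm. So, for any measure on $J$ with infinite support,
\begin{equation}\label{HS}
\|[\Pi_n,z]\|_{HS}^2=2a_n^2\le2\max_J|z|^2 .
\end{equation}
Let $\mathbb E$ be the expectation for the probability measure on $J^n$ proportional to $\prod_{i<k}|x_i-x_k|^2d\mu^{\otimes n}$, and let $K_n=\sum_{k\le n}|p_k|^2$. We use a standard variance estimate for such ensembles (compare \cite{BD}). For a real Lipschitz function $\psi$ on $J$ consider
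$$
s\mapsto\log\mathbb E\,e^{s\sum\psi(x_i)}=\log\det\bigl(\langle e^{s\psi}p_b,p_a\rangle\bigr)_{a,b<n}.
$$
Its derivative at $0$ is $\int\psi K_{n-1}d\mu$. Its second derivative is $\frac12\|[\Pi_n,\psi]\|^2_{HS}$, computed for the measure $e^{s\psi}\mu$. The kernel of $[\Pi_n,\psi]$ is at most $\operatorname{Lip}\psi$ times that of $[\Pi_n,z]$ in modulus. So \eqref{HS} gives
\begin{equation}\label{var}
\log\mathbb E\,e^{\sum\psi(x_i)}=\int\psi K_{n-1}\,d\mu+O\bigl((\operatorname{Lip}\psi)^2\bigr).
\end{equation}
We also need two formulas of Heine type (compare \cite{BDS}):
\begin{equation}\label{Heine}
\mathbb E\prod|z-x_i|^2=\gamma_n^{-2}K_n(z),\qquad
\mathbb E\prod\frac{z-x_i}{\zeta-x_i}=(\zeta-z)G_n(z,\zeta).
\end{equation}
The first is the formula for the one point function of $n+1$ points. In the second, both sides are polynomials $h(z)$ of degree $\le n$ such that $h(\zeta)=1$ and $h/(\zeta-\cdot)\perp z^k$ for $k<n$. These properties determine $h$. For the left side the orthogonality holds because the antisymmetrization of $z^k\prod_{i<l}(x_i-x_l)$ in the $n+1$ variables vanishes.

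The function
$$
H_n(z)=\int\log|z-x|\,K_{n-1}(x)\,d\mu(x)-ng(z)
$$
is harmonic in $\Omega$ and vanishes at infinity. By \eqref{var} and \eqref{Heine},
\begin{equation}\label{Kn}
K_n\asymp\gamma_n^2e^{2ng+2H_n}\qquad\text{on }\{g\ge t\}.
\end{equation}
Let $m=\lfloor n/d\rfloor$. Since $K_n(z)=\max\{|h(z)|^2:\deg h\le n,\ \|h\|=1\}$, the expansion \eqref{digits} gives $K_n\asymp K_m\circ f$ on $\{g=t\}$. With Lemma \ref{gamma} we get $H_n=H_m\circ f+O(1)$ there. As $H_m(\infty)=0$, Harnack's inequality gives $\theta=\theta(t)<1$ such that
$$
\max_{g=t}|H_n|\le\max_{g=dt}|H_m|+C\le\theta\max_{g=t}|H_m|+C .
$$
Since $H_0=0$, the functions $H_n$ are uniformly bounded on $\{g\ge t\}$.

Now \eqref{g1} is the upper bound in \eqref{Kn}. The lower bound gives \eqref{g2}, because $r_n(\zeta)=\langle G_n(\cdot,\zeta),p_n\rangle$ and
$$
\|G_n(\cdot,\zeta)\|=\min_{\deg h\le n,\ h(\zeta)=1}\Bigl\|\frac h{\zeta-\cdot}\Bigr\|\le CK_n(\zeta)^{-1/2}.
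$$
Finally, \eqref{g3} follows from \eqref{Heine} and from \eqref{var} with $\psi=\log|z-\cdot|-\log|\zeta-\cdot|$. \qed

\section{The two weight estimate}\label{sTW}

We need a version of \eqref{digits} for $T=f^j$ with constants independent of $j$. Put $Z=J\cup\{0<g\le d\tau\}$. This compact set is disjoint from the closure of the critical orbits.

\begin{lemma}\label{frame}
For each $j$ there are bounded holomorphic functions $e_1,\dots,e_D$ on $U_j$ with two properties.

{\rm(a)} Every bounded holomorphic $p$ on $U_j$ equals $\sum_ke_k\,\bp_k\circ T$ with $\bp_k$ holomorphic in $U$.

{\rm(b)} For $w\in Z$, the $D\times D$ matrix $\bigl(W(z)^{1/2}e_k(z)\bigr)_{T(z)=w,\ k\le D}$ and its inverse are bounded uniformly in $w$ and $j$.
\end{lemma}

If all critical points escape, one can take constant multiples of the indicators of the components of $U_j$. The proof is needed for attracting cycles in $K$.

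\begin{proof}
It is enough to work on one component $I$ of $U_j$. Use Riemann maps of $I$ and of $T(I)$, the latter chosen once for each component of $U$. Then $T$ becomes a finite Blaschke product $b$. The point $w$ stays in a fixed compact subset of the disc, at a fixed distance from the critical values. The Schwarz lemma for $b$ and for its local inverses gives
$$
(1-|z|^2)|b'(z)|\asymp1\qquad\text{if }b(z)=w.
$$
This is Carleson's condition for the zeros of $(b-w)/(1-\bar wb)$. By the interpolation theorem \cite[Ch.~VII]{G}, the Gram matrix of the normalized Szeg\H o kernels at these points is uniformly bounded together with its inverse.

Let $u_k$ be an orthonormal basis of $H^2\ominus bH^2$. On the fiber,
$$
\sum_ku_k(z)\overline{u_k(z')}=\frac{1-|w|^2}{1-z\bar z'}.
$$
So the square matrix $(|b'(z)|^{-1/2}u_k(z))$ is uniformly bounded together with its inverse. Put $e_k=u_k/O$, where $O$ is outer and $|O|^2=|b'|W$ on the boundary. Then (a) holds, because the functions $b^lu_k$ form a basis of $H^2$. For (b) we must check that $|O|^2\asymp|b'|W$ on $I\cap T^{-1}(Z)$.

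Let $\mathfrak g_i$ be the Green function of $U_i$, and let $\phi_i$ be the harmonic extension of $\phi|_{\partial U_i}$ to $U_i$. Put
$$
\varepsilon_i=\phi_i-\phi+\sum_{c\in K,\ f'(c)=0}\mathfrak g_i(\cdot,c),
$$
with multiplicities. The Poisson--Jensen formula and the chain rule give
$$
\log\frac{|O|^2}{|b'|W}=\sum_{s<j}\varepsilon_{j-s}\circ f^s .
$$
Every point of $Z$ can be joined to $\partial U$ by a path of bounded length that stays at a fixed distance from the critical orbits. Lifting these paths, we get from hyperbolicity that $\operatorname{dist}(z,\partial U_i)\le C\theta^i$ on $f^{-i}(Z)$, with $\theta<1$. By Beurling's estimate, Brownian motion from such a point $z$ travels a distance $\rho$ before leaving $U_i$ with probability at most $C(\theta^i/\rho)^{1/2}$. The function $\phi$ is H\"older, and the points $c$ are at a positive distance from $Z\supset f^{-i}(Z)$. Hence $|\varepsilon_i|\le C\theta_1^i$ on $f^{-i}(Z)$, with $\theta_1<1$, and the sum is bounded.
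\end{proof}

For a pair $(p,r)$ on $U_j$ we now have vectors $\bp=(\bp_k)$ and
$$
\br_k(w)=\sum_{T(z)=w}\frac{e_k(z)r(z)}{T'(z)},\qquad\mathbf u_k=\cL^j(e_k\bar p).
$$
The operation $h\mapsto\sum_{T(z)=w}h(z)/T'(z)$ takes functions holomorphic in $U_j$ to functions holomorphic in $U$. It takes $1/(z-x)$ to $1/(w-T(x))$. Since $e_kr-\cC(e_k\bar p)$ is holomorphic in $U_j$, we see that $\br-\cC\mathbf u$ is holomorphic in $U$. Property (b) gives
\begin{equation}\label{equiv}
|\bp|^2\asymp\cL^j|p|^2\ \text{ on }Z,\qquad|\br|^2\asymp\hL^j|r|^2\ \text{ on }Z\setminus J,\qquad|\mathbf u|\asymp|\bp|\ \text{ on }J.
\end{equation}

\begin{lemma}\label{step}
Let $\xi=(p,r)$ be a pair on $U_{j-1}$, let $V$ be a component of $U$, and let $1\le\ell\le m=m_j$. On $\Gamma_0\cap V$ we have, with $C$ independent of $\ell$,
\begin{align*}
\lambda_j^{-1}|\bp|&\le Ce^{\ell\tau}\frac{\gamma_{m+\ell}}{\gamma_m}\|1_{T^{-1}V}\,p\|+Ce^{-\ell\tau}X_{j-1}(\xi),\\
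\lambda_j|\br|&\le Ce^{\ell\tau}\frac{\gamma_m}{\gamma_{m-\ell}}\|1_{T^{-1}V}\,p\|+Ce^{-\ell\tau}X_{j-1}(\xi).
\end{align*}
\end{lemma}

\begin{proof}
Replace $\bp,\br,\mathbf u$ by zero outside $V$. For $w\in\Gamma_0$ the residue theorem gives
\begin{align*}
\bp(w)&=(\Pi_{m+\ell+1}\bp)(w)+\oint_{\Gamma_{-1}}G_{m+\ell+1}(w,\zeta)\bp(\zeta)\,d\zeta,\\
\br(w)&=\int G_{m-\ell}(x,w)\mathbf u(x)\,d\mu(x)-\oint_{\Gamma_{-1}}G_{m-\ell}(z,w)\br(z)\,dz .
\end{align*}
The first terms are estimated by \eqref{g1}, \eqref{g2} and \eqref{equiv}. By \eqref{g3} the kernels in the second terms are at most $Ce^{-(m+\ell)(d-1)\tau}$ and $Ce^{(m-\ell)(d-1)\tau}$. Since $f^{-1}(\Gamma_{-1})=\Gamma_0$, on $\Gamma_{-1}$ we have
$$
|\bp|\le C\lambda_{j-1}X_{j-1}(\xi),\qquad|\br|\le C\lambda_{j-1}^{-1}X_{j-1}(\xi).
$$
It remains to note that $\lambda_{j-1}\asymp\lambda_je^{m(d-1)\tau}$, by Lemma \ref{gamma}.
\end{proof}

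Taking $\ell=L$ large, we obtain $X_j\le C_L\Lambda(m_j)\|p\|+(2C_0)^{-1}X_{j-1}$. Iteration and \eqref{Lam} prove Theorem \ref{TW}. \qed

\medskip

We record one more formula. If $\xi=(p,r)$ is a pair on $U_i$, then $h=pr-\cC|p|^2$ is holomorphic in $U_i$. So for $j>i$ and $w\in\Gamma_0$,
\begin{equation}\label{trace}
\sum_k\bp_k(w)\br_k(w)=\sum_{T(z)=w}\frac{p(z)r(z)}{T'(z)}=\int\frac{|p|^2d\mu}{w-T}+\oint_{\Gamma_i}\frac{h\,dz}{T-w}.
\end{equation}
On $\Gamma_i$ we have $|h|\le C_i(X_i(\xi)^2+\|p\|^2)$, while $\min_{\Gamma_i}|T|\to\infty$ as $j\to\infty$. So, if $X_i(\xi)$ and $\|p\|$ are bounded, the last term tends to zero as $j\to\infty$, uniformly in $n$.

\section{Proof of the noncommutative PFR theorem}\label{sNC}

Fix a regular sequence along which $\pi$ exists. For finitely supported $x$ let $\nu_x$ be the weak limit of $|p_x|^2\mu$.

Call a complex measure on $J$ {\it annihilating} if it gives zero integral to every polynomial. By Bishop's form of the F.~and M.~Riesz theorem \cite{Bi,Gam}, an annihilating measure vanishes on each Borel set that is null for the harmonic measures of all components of the interior of $K$. In particular, it is zero if $K$ has no interior. Disconnectedness enters the proof only through the following property.

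\medskip
\noindent{\bf (S)} {\it There is a completely invariant Borel set $S\subset J$ which carries every $\nu_x$, and on which every annihilating measure vanishes.}

\begin{lemma}\label{leak}
If $J$ is disconnected, then $\nu_x(K_0)=0$ for every component $K_0$ of $K$. Hence {\rm(S)} holds, with $S$ equal to $J$ minus the boundaries of the components of the interior of $K$.
\end{lemma}

\begin{proof}
Suppose $\nu_x(K_0)>0$, and let $\varepsilon>0$. For large $i$, the component $I\supset K_0$ of $U_i$ satisfies $\nu_x(I\setminus K_0)\le\varepsilon^2\nu_x(I)$. Consider the pair $(p,r)=\nu_x(I)^{-1/2}1_I\,\xi_x$ on $U_i$. Then $\|p\|\to1$ and $X_i$ is bounded. By Theorem \ref{TW} and \eqref{Lam}, for large good $j$ we have $\limsup_n(X_j+X_{j-1})\le C$, with $C$ independent of $\varepsilon$.

The set $T(K_0)$ is connected, so it misses some component $V$ of $U$. Thus $\lim_n\|1_{T^{-1}V}\,p\|\le\varepsilon$. Fix $\ell$, and let $m=m_j$. If $d^s>2\ell$, at most one integer in $(m-\ell,m+\ell]$ is divisible by $d^s$. So, by Lemma \ref{gamma}, one of the ratios $\gamma_{m+\ell}/\gamma_m$ and $\gamma_m/\gamma_{m-\ell}$ is at most $C_\ell$. Use the corresponding line of Lemma \ref{step} for one of $\bp,\br$, and the bound on $X_j$ for the other. We get
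$$
\limsup_n\max_{\Gamma_0\cap V}\Bigl|\sum_k\bp_k\br_k\Bigr|\le C_\ell\varepsilon+Ce^{-\ell\tau}.
$$
But the Cauchy transform of a probability measure on $J$ cannot vanish on a curve in $\Omega$. By compactness its maximal modulus on $\Gamma_0\cap V$ is at least a fixed $c>0$. Choosing first $\ell$, then $\varepsilon$, then $j$, we contradict \eqref{trace}.
\end{proof}

\begin{lemma}\label{rep}
Under {\rm(S)}, $\pi$ is multiplicative, and every closed invariant subspace of $\pi(z)$ is invariant under $\pi(\bar z)$.
\end{lemma}

\begin{proof}
Call $A\in\fA$ {\it tight} if for each finitely supported $x$ and each $\varepsilon>0$ there is a finitely supported $y$ with $\limsup_n\|Ap_x-p_y\|<\varepsilon$. Tight operators form a norm closed algebra, on which $\pi$ is multiplicative. To prove that $A$ is tight it is enough to show $\langle Ap_x,u\rangle\to0$, along any subsequence, for unit vectors $u=u(n)$ of two kinds. Here $i(n)\to\infty$, and either
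\begin{itemize}
\item $u$ is {\it low}: a polynomial of degree $<n-i(n)$, or
\item $u$ is {\it high}: orthogonal to the polynomials of degree $\le n+i(n)$.
\end{itemize}

For low $u$ every weak limit of $u\bar p_x\mu$ is annihilating. For high $u$ so is every weak limit of $p_x\bar u\mu$. By the Cauchy inequality these limits are absolutely continuous with respect to $\nu_x$. By (S) they vanish. Hence every $\psi\in C(J)$ is tight.

Next consider $E_j^*$. For low $u$, $E_ju$ is a polynomial of low degree, so $\langle E_j^*p_x,u\rangle=0$ for large $n$. Let $u$ be high. Since $W$ is tight, $E_j^*p_x=W^{-1}E_jWp_x$ can be approximated by $W^{-1}E_jp_y$. Any weak limit of $(E_jp_y)\bar u\mu$ is annihilating. As $|E_jp_y|^2\le E_j|p_y|^2$, it is absolutely continuous with respect to the measure $\psi\mapsto\int E_j^*\psi\,d\nu_y$. This measure is carried by $S$, because $S$ is completely invariant. So the weak limit vanishes. Thus $E_j^*$ is tight, and so are $E_j=WE_j^*W^{-1}$ and all of $\fA$.

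Now $\pi(z)$ is normal, and its spectral measure is carried by $S$. Let $x$ lie in an invariant subspace of $\pi(z)$ and let $y$ be orthogonal to this subspace. The measure $\psi\mapsto\langle\pi(\psi)x,y\rangle$ is annihilating and is carried by $S$. So it is zero, and $\langle\pi(\bar z)x,y\rangle=0$.
\end{proof}

\begin{lemma}\label{irr}
The family $\pi(\fA)$ has no nontrivial closed invariant subspace.
\end{lemma}

\begin{proof}
The family is self-adjoint. If it had such a subspace, then for every $\varepsilon>0$ there would be finitely supported unit vectors $x,y$ with
\begin{equation}\label{orth}
|\langle\pi(A)x,y\rangle|+|\langle\pi(A)y,x\rangle|\le\varepsilon\|A\|,\qquad A\in\fA.
\end{equation}
Fix a large good $j$. Let $\bp,\br$ be the vectors of the pair $\xi_x$, and $\tilde\bp,\tilde\br$ those of $\xi_y$. Form the matrix functions $B=(\bp_k\tilde\br_l)$ and $\tilde B=(\tilde\bp_k\br_l)$. By \eqref{good} and \eqref{equiv}, their Hilbert--Schmidt norms on $\Gamma_0$ are at most $C$ for large $n$. Moreover,
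$$
\operatorname{tr}B\tilde B=\Bigl(\sum_k\bp_k\br_k\Bigr)\Bigl(\sum_l\tilde\bp_l\tilde\br_l\Bigr).
$$
By \eqref{trace} each factor is, up to a small error, the Cauchy transform of a probability measure on $J$. The product of two such transforms is $w^{-2}+\dots$ at infinity. So, for large $j$,
\begin{equation}\label{half}
\Bigl|\oint_{\Gamma_0}w\operatorname{tr}B\tilde B\,dw\Bigr|\ge\frac12 .
\end{equation}

On the other hand $B=B_0+B_1$, where $B_0$ is holomorphic in $U$ and
$$
B_1(w)_{kl}=\cC\bigl(\bp_k\,\cL^j(e_l\bar p_y)\bigr)(w)=\bigl\langle(w-T)^{-1}e_l\,\bp_k\circ T,\ p_y\bigr\rangle .
$$
By Lemma \ref{frame}(b), every $\psi\in L^2(\mu)$ can be written as $\sum e_k\,\psi_k\circ T$, with $\sum\|\psi_k\|^2\asymp\|\psi\|^2$. Inverting the matrix in (b), we see that $\psi_k\circ T=E_j(e_k^\sharp\psi)$ for some $e_k^\sharp\in C(J)$. Hence, for $w\in\Gamma_0$ and a matrix $c$ with $\|c\|_{HS}\le1$, the operator
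$$
A_{c,w}\psi=(w-T)^{-1}\sum_{k,l}c_{kl}\,e_l\,\psi_k\circ T
$$
belongs to $\fA$, and its norm is bounded independently of $j$. We have $\sum c_{kl}B_1(w)_{kl}=\langle A_{c,w}p_x,p_y\rangle$. For fixed $j$ these operators form a compact set. So \eqref{orth} gives
$$
\limsup_n\max_{\Gamma_0}\|B_1\|_{HS}\le C\varepsilon .
$$
The same applies to $\tilde B=\tilde B_0+\tilde B_1$. By Cauchy's theorem $\oint_{\Gamma_0}w\operatorname{tr}B_0\tilde B_0\,dw=0$. So the left side of \eqref{half} is at most $C\varepsilon$ for large $n$, where $C$ does not depend on $x,y,j$. This is a contradiction.
\end{proof}

The three lemmas prove Theorem \ref{NC}.

\section{Integer points. Pressure and limit periodicity}

It remains to understand what happens when $a_n$ is small. In the next two lemmas $J$ may be connected.

\begin{lemma}\label{small}
Suppose $a_n\to0$ along a sequence. Then, along it, $n\rightsquigarrow0$ and $a_n/a_{n/d}\to e^{\Delta/2}$. Moreover \eqref{limits} holds with $F_0=1$ and with the orthogonal sum $N_0$ given by \eqref{split}.
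\end{lemma}

\begin{proof}
By Lemma \ref{gamma}, $n\rightsquigarrow0$ and $a_{n/d^i}\to0$ for each $i$. Let $m=n/d$. By \eqref{HS} and the Stone--Weierstrass theorem,
\begin{equation}\label{comm}
\|[\Pi_n,\psi]\|+\|[\Pi_m,\psi]\|\to0,\qquad\psi\in C(J).
\end{equation}
Write $u\approx v$ if $\|u-v\|\to0$. Put
$$
u=p_m\circ f,\qquad v=e^{-\phi}\,(p_{m-1}\circ f)/\overline{f'}.
$$
Expand a polynomial $h$ of degree $<n$ as in \eqref{digits}, so that $\deg h_k<m$. By \eqref{comm},
$$
\langle h,u\rangle=\sum_k\langle h_k\cL(z^k),p_m\rangle=o(\|h\|).
$$
So $\Pi_nu\approx0$. Next, $\sum_{f(z)=w}z^k/f'(z)=\delta_{k,d-1}$ for $k<d$. Hence $\langle h,v\rangle=\langle h_{d-1},p_{m-1}\rangle$, which means $\Pi_nv=(\gamma_{n-1}/\gamma_{m-1})p_{n-1}$. Also $v=\sum_{k<d}z^k(\psi_kp_{m-1})\circ f$ with fixed $\psi_k\in C(J)$, so $v\approx\Pi_nv$ by \eqref{comm}. Thus
\begin{equation}\label{uv}
u\approx\frac{\gamma_m}{\gamma_n}\,p_n,\qquad v\approx\frac{\gamma_{n-1}}{\gamma_{m-1}}\,p_{n-1}.
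\end{equation}
Note that $|u|^2\mu=\cL^*(|p_m|^2\mu)$ and $|v|^2\mu=\hL^*(|p_{m-1}|^2\mu)$.

Pass to a subsequence along which, for every $i$ and $k=n/d^i$, the measures $|p_k|^2\mu$, $|p_{k-1}|^2\mu$ and the functions $P_k\Phi^{-k}$ have limits $\nu_i$, $\hat\nu_i$, $F^{(i)}$. By \eqref{uv}, $\nu_i$ is proportional to $\cL^*\nu_{i+1}$, and $\hat\nu_i$ to $\hL^*\hat\nu_{i+1}$. The PFR theorem \eqref{PFR} now gives $\nu_i=\mu$ and $\hat\nu_i=\hat\mu$. Taking norms in \eqref{uv}, we get $\gamma_m/\gamma_n\to1$ and $\gamma_{n-1}/\gamma_{m-1}\to e^{\Delta/2}$. This is the claim on $a_n/a_m$. By \eqref{uv} and \eqref{g1}, $F^{(i)}=F^{(i+1)}\circ f$ near infinity. So $F^{(0)}=1+O(z^{-d^i})$ for all $i$, and $F^{(0)}=1$.

Let $\hat p_s$ be the orthonormal polynomials of $\hat\mu$. The functions $p_sp_n$, $s\ge0$, are asymptotically orthonormal and have degree $n+s$. They satisfy $\Pi_n(p_sp_n)\approx0$ by \eqref{comm}. The functions $\overline{\hat p_s}\,p_{n-1}$ are asymptotically orthonormal, lie asymptotically in the range of $\Pi_n$, and are orthogonal to the range of $\Pi_{n-1-s}$. Their inner products with $p_{n+s}$ and $p_{n-1-s}$, respectively, are positive. Induction on $s$ gives
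$$
p_{n+s}\approx p_sp_n,\qquad p_{n-1-s}\approx\overline{\hat p_s}\,p_{n-1}.
$$
This proves \eqref{split}. The two off-diagonal blocks vanish by \eqref{comm}.
\end{proof}

\begin{lemma}\label{pos}
If $\Delta>0$, then $\inf a_n>0$.
\end{lemma}

\begin{proof}
Otherwise $a_n\to0$ along a sequence with $a_n=\min_{k\le n}a_k$. Along it $a_n/a_{n/d}\le1$, contrary to Lemma \ref{small}.
\end{proof}

\begin{lemma}\label{neg}
If $J$ is disconnected and $\Delta\le0$, then $a_n\to0$ as $n\rightsquigarrow0$.
\end{lemma}

\begin{proof}
Suppose that $a_n\ge c>0$ along a sequence $n\rightsquigarrow0$.

{\it Step 1: we may assume that the sequence is regular.} Let $m,m'$ be positive multiples of $q$. Since $q>2L$, Lemma \ref{gamma} gives $\Lambda(m)\le C/a_m$. Take $n=d^jm$ and $n'=d^jm'$. For the pairs $(p_n,r_n)$ and $(p_{n-1},r_{n-1})$ we have $X_0\le C\Lambda(n)\le CC_0^j\Lambda(m)$. So $X_j\le C/a_m$ by Theorem \ref{TW}. The same holds for $n'$, and \eqref{pairing} gives
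$$
\frac{\gamma_{n-1}}{\gamma_{n'-1}}\le\frac{C\gamma_m}{\gamma_{m'}a_ma_{m'}},\qquad
\frac{\gamma_{n'}}{\gamma_n}\le\frac{C\gamma_{m'}}{\gamma_ma_ma_{m'}}.
$$
Multiplying, we find
\begin{equation}\label{compare}
a_{d^jm}\le C(a_ma_{m'})^{-2}\,a_{d^jm'}.
\end{equation}
Write our sequence as $n_k=d^{l_k}s_k$, where $q\mid s_k$ and $dq\nmid s_k$. We may assume that $l_k$ increases. Then $a_{s_k}\asymp1\asymp a_{n_k}$. For $i<k$, two applications of \eqref{compare} give
$$
c\le a_{d^{l_k}s_k}\le Ca_{d^{l_k}s_i}=Ca_{d^{l_k-l_i}n_i}\le C'a_{d^{l_k-l_i}s_k}.
$$
The last index is $n_k/d^{l_i}$. So all the levels $l_i$ are good.

{\it Step 2: an invariant subspace.} Pass to a subsequence along which $\pi$ and the following limits exist. For a polynomial $h$ put
$$
x^h_a=\lim\gamma_n\oint h\,r_{n+a}\Phi^ndz,\qquad
\eta_a=\lim\gamma_n^{-1}\oint p_{n+a}\Phi^{-n}dz,\qquad
\beta_j=\lim\frac{\gamma_n}{\gamma_{m_j}}.
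$$
Then $x^h_a=0$ for $a>\deg h$ and $\eta_a=0$ for $a<-1$. Also $x^1_0=1$ and $\eta_{-1}=\lim a_n>0$.

By \eqref{PFR} and bounded distortion, $\cL^j1\asymp1$ and $\hL^j1\asymp e^{j\Delta}\le1$ on $\Gamma_0$. Arguing as for \eqref{pairing} and using \eqref{good}, we get
$$
|\langle x^h,y\rangle|\le C_h\beta_j\|y\|,\qquad\Bigl|\sum\eta_ay_a\Bigr|\le C\beta_j^{-1}\|y\|
$$
for finitely supported $y$ and large good $j$. As $x^1$ and $\eta$ are nonzero, $\beta_j\asymp1$ on the good levels. So $x^h,\eta\in\ell^2(\ZZ)$.

Before the limit, the $x^h_a$ are the coefficients of the polynomial part of $\gamma_nh\Phi^n$ in the basis $p_{n+a}$. So, as in \eqref{inter},
$$
\pi(z)x^h=x^{zh},\qquad\pi(E_j)x^h=x^{E_jh},\qquad\sum_a\eta_ax^h_a=\oint h\,dz=0.
$$
The closed span of the vectors $x^h$ is therefore nonzero, proper, and invariant under $\pi(z)$ and all $\pi(E_j)$. By Theorem \ref{NC} it is invariant under $\pi(\bar z)$, hence under $\pi(\fA)$. This contradicts irreducibility.
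\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{phase}]
By Theorem \ref{unique} and Lemma \ref{pos}, the limits \eqref{limits} exist unless $\Delta\le0$ and $\kappa\in\ZZ$. In that case Lemmas \ref{neg} and \ref{small} give both limits for $\kappa=0$. A shift gives $N_\kappa$ for $\kappa\in\ZZ$. By Cramer's rule,
$$
P_k(\zeta)/P_{k+1}(\zeta)=\langle(\zeta-\Pi_{k+1}z\Pi_{k+1})^{-1}p_k,p_k\rangle .
$$
Each Laurent coefficient of this function at infinity is a fixed polynomial in finitely many entries $M_{k+a,k+b}$ (compare \cite{Si}). So these ratios converge, and $F_\kappa$ exists for $\kappa\in\ZZ$.

We check that the matrix \eqref{split} is normal. If $K_0$ is a component of $K$, then $\cL^j1_{K_0}$ vanishes on some component of $U$, and it tends to $\mu(K_0)h_\phi$ in $L^1(\mu)$. So $\mu(K_0)=0$. Thus $\mu$ is carried by the set $S$ of Lemma \ref{leak}, and the polynomials are dense in $L^2(\mu)$. The same holds for $\hat\mu$. Hence both blocks are normal.

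The limits exist along every sequence $n\rightsquigarrow\kappa$, for every $\kappa$ in the compact group $\ZZ_d$. A diagonal argument shows that they are continuous in $\kappa$ and that $M_{n+a,n+b}-(N_n)_{ab}\to0$. A continuous function on $\ZZ_d$ restricts to a limit periodic sequence. If $\Delta\le0$, then \eqref{split} gives $(N_n)_{ab}=(N_0)_{n+a,n+b}=M_{n+a,n+b}$ whenever $n+a,n+b\ge0$.
\end{proof}

\section{Connected Julia sets}

We prove Theorem \ref{conn}. Now $\phi=-\log d$ and $E_j=E_j^*$. If $K$ is a disc, then $P_n=\Phi^n$ and there is nothing to prove. Otherwise $J$ is neither a circle nor a segment, and $\dim J>1$ by Zdunik's theorem \cite{Z}. By \eqref{dim} and Lemma \ref{pos}, $\inf a_n>0$. So all levels are good. Take any sequence $n\rightsquigarrow\kappa$ along which $\pi$ exists.

We first verify (S). Let $z_0\in K$ be an attracting point of period $s$, and let $\sigma$ be the harmonic measure at $z_0$ of its Fatou component. On this component $f^s$ is conjugate to a Blaschke product of degree at least two fixing $0$. So $\sigma$, like $\omega$, is invariant and ergodic for $f^s$. If $\sigma=\omega$, then $g(z)=\int\log|z-x|\,d\sigma(x)=\log|z-z_0|$ in $\Omega$, and $K$ is a disc. Hence $\sigma\perp\omega$. Take an $\omega$-null Borel set that carries all these measures $\sigma$, and let $S$ be the complement in $J$ of its grand orbit. Then $\omega(S)=1$. Every bounded Fatou component is mapped onto one that contains an attracting periodic point. So all annihilating measures vanish on $S$.

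It is enough to show that $S$ carries $\nu=\lim|p_{n+a}|^2\omega$ for each $a$. Since $p_kr_k=\cC|p_k|^2$, the estimate \eqref{good} shows that the Cauchy transform $R$ of $\nu$ satisfies $\sup_j\int_{\Gamma_j}|R\,dz|<\infty$. So $(R\circ\Psi)\Psi'$ belongs to $H^1$ outside the unit disc. The map $\Psi$ is continuous up to the circle and carries arc length to $\omega$. Therefore there is a measure $\nu_1\ll\omega$ such that $\nu-\nu_1$ is annihilating. Then $\nu(S)=\nu_1(S)=\nu_1(J)=1$. This proves (S). By Lemmas \ref{rep} and \ref{irr}, $\pi$ is an irreducible representation.

Now repeat the proof of Theorem \ref{unique}, with the powers of $\Phi$ in place of the second sequence:
$$
Y_{ab}=\lim\gamma_n^{-1}\oint p_{n+b}\,\Phi^{-n-a-1}\Phi'\,dz,\qquad
Y'_{ab}=\lim\gamma_n\oint\Phi^{n+b}\,r_{n+a}\,dz .
$$
These matrices are upper triangular and mutually inverse. They have positive diagonals, and $Y_{00}=1$. On $\Gamma_j$ we have $|\Phi'|\asymp|T'|/D=W|T'|$, and the powers of $\Phi$ are orthogonal with respect to $|\Phi'dz|$. Put $\beta_j=\lim\gamma_n/\gamma_{m_j}$. The Cauchy inequality and \eqref{good} give, for finitely supported $x,y$ and large $j$,
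$$
|\langle Yx,y\rangle|\le C\beta_j^{-1}\|x\|\|y\|,\qquad|\langle Y'x,y\rangle|\le C\beta_j\|x\|\|y\|.
$$
As before, $\beta_j\asymp1$ and both matrices are bounded. The operator $Y$ intertwines $\pi(z)$ with multiplication by $\Psi$ on $L^2$ of the circle, which is normal. It intertwines the self-adjoint operator $\pi(E_j)$ with the orthogonal projection onto the coordinates $a$ for which $D$ divides $\kappa+a$. So $Y^*Y$ commutes with $\pi(\fA)$, and again $Y=I$. This identifies $\pi(z)$, and $Y_{a0}=\delta_{a0}$ says that $P_n\Phi^{-n}\to1$. The limits do not depend on the subsequence, so Theorem \ref{conn} is proved. \qed

\end{document}
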